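\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{main}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}\newcommand{\HP}{\mathbb{HP}}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\rk}{rk}

\title[Positive curvature and symmetry rank six]{Positive curvature on symmetric spaces and elliptic manifolds with symmetry rank six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
No simply connected compact symmetric space of rank at least two carries a positively curved metric of symmetry rank at least six. More generally, a rationally elliptic, positively curved manifold on which $T^5$ acts effectively and isometrically with a fixed point is rationally a sphere or a complex or quaternionic projective space. This is false for $T^4$. For arbitrary positively curved manifolds we improve both coefficients in Kennard's logarithmic symmetry rank bound.
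\end{abstract}
\maketitle

\section{Introduction}

Throughout, $M^n$ is a closed, connected, orientable manifold. Cohomology is rational unless stated otherwise, and curvature means sectional curvature. The \emph{symmetry rank} is the rank of the isometry group.

A manifold is \emph{standard} if it has the rational cohomology ring of a point, a sphere, $\CP^m$ or $\HP^m$. It is \emph{elliptic} if $H^1=0$ and its minimal Sullivan model is finitely generated. For simply connected manifolds this is the usual rational ellipticity, which the Bott conjecture predicts in nonnegative curvature.

\subsection*{Previous results}
Let $M^n$ be simply connected and positively curved, with symmetry rank $r$. Kennard \cite[Theorems A and C]{Ke} proved the following.
\begin{itemize}
\item[(K1)] If $r\ge 2\log_2n+7$ and $M$ has the rational cohomology of a simply connected compact symmetric space $N$, then $N$ is a product of spheres times either a rank one space or a real Grassmannian of rank two or three.
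\item[(K2)] If $r\ge2\log_2n+c/2-1$, then $H^*(M)$ is $4$-periodic up to degree $c$.
\end{itemize}
Earlier, Wilking \cite{Wi} had determined $H^*(M)$ for $r\ge n/4+1$, $n\geq 10$, and for $r\ge n/6+1$, $n\ge6000$. Amann and Kennard \cite{AK1,AK2} found further obstructions under logarithmic bounds. The best results we know with bounds independent of $n$ are these.
\begin{itemize}
\item If $n$ is even and the odd Betti numbers vanish, then $M$ is standard for $r\ge7$ by Kennard, Wiemeler and Wilking \cite{KWW1}, and for $r\ge 6$ by Nienhaus \cite{Ni}.
\item If $n$ is odd and $T^8$ acts, then $M$ is a rational sphere provided that its odd Betti numbers vanish below the middle dimension, or that $M$ is elliptic and the action has \emph{no} fixed point \cite{KWW1}.
\item $M$ is standard if $T^9$ acts with a fixed point near which all isotropy groups have an odd number of components \cite{KWW2}.
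\item Fixed point components of $T^4$ are standard \cite{Ni}. By Nienhaus and Wulle \cite{NW}, those of $T^3$ are standard or rationally $S^2\times\HP^m$. They ask whether the last case occurs.
\end{itemize}
A symmetry hypothesis is needed to exclude symmetric spaces of higher rank, since Brendle and Hung \cite{BH} have constructed a positively curved metric on $S^2\times S^2$.

\subsection*{New results}
Our main hypothesis is:
\begin{itemize}
\item[(H)] $M$ is positively curved, and $T^5$ acts effectively and isometrically with a fixed point.
\end{itemize}
By the Berger--Sugahara theorem, (H) holds whenever $M$ is positively curved and $r\ge6$. In even dimensions $r\ge5$ suffices.

\begin{main}\label{sym}
Assume {\rm (H)}, and let $N$ be a simply connected compact symmetric space.
\begin{enumerate}
\item[(a)] If $H^*(M;\Q)\cong H^*(N;\Q)$ as graded rings, then $N$ is a sphere, a complex or quaternionic projective space, or an odd quadric $SO(m+2)/SO(2)\times SO(m)$ with $m$ odd.
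\item[(b)] If $H^*(M;\Z)\cong H^*(N;\Z)$ as graded rings, then $N$ has rank one.
\end{enumerate}
In particular, no simply connected compact symmetric space of rank at least two has a positively curved metric of symmetry rank at least six. In even dimensions five suffices.
\end{main}

Thus the bound in (K1) becomes a constant and the exceptions disappear. The odd quadric has to be listed in (a) because it is a rational $\CP^m$. Part (a) comes from the next two theorems.

\begin{main}\label{ell}
If $M$ satisfies {\rm (H)} and is elliptic, then $M$ is standard.
\end{main}

\begin{main}\label{even}
If $M$ is even-dimensional and positively curved, has vanishing odd Betti numbers, and has symmetry rank at least five, then $M$ is standard.
\end{main}

The number five is optimal in both theorems. The Wallach manifold $F_4/Spin(8)$ is elliptic, has no odd cohomology, and has an isometric $T^4$-action with fixed points, but it is not standard.

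The Berger space $B^{13}$ has symmetry rank four and the rational cohomology of $\CP^2\times S^9$. So the best symmetry rank bound in Theorem \ref{sym}(a) is five or six. The case left open here is that of $T^5$-actions without fixed points in odd dimensions.

We also improve (K2). Call a manifold \emph{$c$-standard} if its cohomology ring modulo degrees greater than $c$ agrees with that of a point, $\CP^\infty$ or $\HP^\infty$. In odd dimensions only the point is allowed.

\begin{main}\label{log}
There is an absolute constant $C_0$ with the following property. If $4\le c<n$ and $M^n$ is positively curved with symmetry rank
\[
r\ \ge\ \log_2 n+\min\{\,c/2+4,\ \ 0.36\,c+C_0\,\},
\]
then $M$ is $c$-standard.
\end{main}

For $n>32$ the bound is smaller than that in (K2). The conclusion is also stronger, since it excludes $S^2\times\HP^m$ and all odd cohomology up to degree $c$. Wilking's linear bound remains better when $c$ is close to $n/2$.

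\section{Preliminaries}

Let a torus $T$ act effectively and isometrically on a positively curved $M$. A \emph{stratum} is a component $S$ of the fixed set $M^H$ of a closed subgroup $H\subset T$. It is \emph{toral} if $H$ can be taken connected. Let $K_S$ be the identity component of the kernel of the action on $S$, and put $\rk S=\dim T-\dim K_S$. A toral stratum $S$ is a component of $M^{K_S}$. We use the following known results.

\smallskip
\noindent(P1) \cite[\S1]{KWW1} Strata are closed, totally geodesic, $T$-invariant, orientable and of even codimension. The torus $T$ has a fixed point if $n$ is even, and a subtorus of codimension one has a fixed point if $n$ is odd.

\smallskip
\noindent(P2) \cite{Fr,Wi} In a closed positively curved $n$-manifold, the inclusion of a closed totally geodesic submanifold of codimension $k$ is $(n-2k+1)$-connected. Two such submanifolds with codimensions $k_1\le k_2$ and $k_1+k_2\le n$ intersect. The inclusion of their intersection into the one of codimension $k_2$ is $(n-k_1-k_2)$-connected.

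\smallskip
\noindent(P3) \cite[Theorem A]{Ni}, \cite[Theorem B]{NW} If $\dim H\ge4$, the components of $M^H$ are standard. If $\dim H=3$, each is standard or rationally $S^2\times\HP^m$ with $m\ge1$.

The cited statements concern tori, and the general case follows as in \cite[\S1]{KWW1}. At $p\in M^H$, choose $\dim H$ weights of $H$ that are independent on $\Lie H$, and let $\Gamma$ be their common kernel. Then $H/\Gamma$ is a torus of the same dimension, and it acts effectively on the component of $M^\Gamma$ through $p$.

\smallskip
\noindent(P4) \cite[Theorem C]{Ni} Let $T^d$, $d\ge5$, act effectively on a closed oriented even-dimensional manifold with vanishing odd Betti numbers. If all fixed point components of all subtori of codimension two are standard, then so is the manifold.

\smallskip
\noindent(P5) (Sylvester--Gallai) Suppose a finite set of nonzero real vectors spans a space of dimension at least three. Then it contains independent vectors $\beta_1,\beta_2$ such that every member of the set in their span is a multiple of $\beta_1$ or of $\beta_2$.

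\smallskip
We also use basic equivariant cohomology \cite{AP}. Let a torus $K$ act on a closed manifold $X$, and regard $R_K=H^*(BK)$ as a ring of polynomials on $\Lie K$. By the localization theorem, $H_K^*(X)\to H^*_K(X^K)$ becomes an isomorphism when the nonzero characters are inverted. If $X$ has no odd cohomology, then neither does $X^K$, and $H_K^*(X)$ is a free $R_K$-module on lifts of a basis of $H^*(X)$.

A class $z\in H^*_K(X)$ has a \emph{value} $z(q)\in R_K$ at each $q\in X^K$. The value depends only on the component of $q$. Localization gives:

\smallskip
\noindent(P6) If some classes generate $H_K^*(X)$ as an $R_K$-algebra, then their values separate the components of $X^K$.

\smallskip
The next lemma, including its use of the Pontryagin class, follows the argument of \cite{NW}.

\begin{lemma}\label{Y}
Let $F$ be a toral stratum of dimension $f>0$ with $\dim K_F\ge3$. There is a toral stratum $Y\supsetneq F$ with $\rk Y=\rk F+1$ such that:
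\begin{enumerate}
\item[(a)] the inclusion $F\subset Y$ is $f$-connected;
\item[(b)] some $\pi\in H^4_T(Y)$, restricted to $K_F$, satisfies $\pi(y)\ne\pi(F)$ for all $y\in Y^{K_F}\setminus F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply (P5) to the weights of $K_F$ normal to $F$. Let $K_i\subset K_F$ be the identity component of $\ker\beta_i$. Let $Y_i$ and $W$ be the fixed components through $F$ of $K_i$ and of $(K_1\cap K_2)^0$. Then $\dim Y_i=f+k_i$ and $\dim W=f+k_1+k_2$, where we may assume $0<k_1\le k_2$. Put $Y=Y_1$. By (P2) in $W$, the inclusion $Y_1\cap Y_2\subset Y$ is $f$-connected. So $Y_1\cap Y_2$ is connected and equals $F$. This proves (a).

Let $\pi$ be the equivariant first Pontryagin class of the normal bundle $\nu$ of $Y$ in $W$. Its value at $y\in Y^{K_F}$ is the sum of the squares of the weights of $\nu_y$. In particular $\pi(F)$ vanishes on $\Lie K_2$. If $\pi(y)=\pi(F)$, then $K_2$ acts trivially on $\nu_y$. The component of $W^{K_2}$ through $y$ then has dimension at least $k_2\ge k_1$. By (P2) it meets $Y_2$, so it equals $Y_2$. Hence $y\in Y_1\cap Y_2=F$.
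\end{proof}

\section{Odd dimensions}

The following recognition theorem involves no curvature. Evaluating the Borel model at points of the Lie algebra is a technique of Allday and Puppe \cite{AP}, and Step 2 below is a pointwise form of Allday's localization theorem for rational homotopy \cite{Al}. We combine these with a dimension estimate for a determinantal locus.

\begin{proposition}\label{odd}
Let $T=T^d$ act smoothly, with a fixed point, on an elliptic manifold $M$. Suppose that for every subtorus $K$ of codimension at most two, each component of $M^K$ has the rational cohomology of an odd-dimensional sphere. Then so does $M$.
\end{proposition}

\begin{proof}
In this proof coefficients are complex. Put $\mathfrak t=\Lie T\otimes\C$ and $R=\C[\mathfrak t]$. Let $\Lambda V$ be the minimal model of $M$, with even generators $x_1,\dots,x_k$ and odd generators $y_1,\dots,y_\ell$, all of degree at least two.

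The Borel construction has a model $(R\otimes\Lambda V,D)$, where $D$ is $R$-linear and reduces modulo $R^{>0}$ to the minimal differential. Base change to $R_K$ gives the model for a subtorus $K$ \cite[\S15]{FHT}. By minimality, the differential of a generator involves only $R$ and generators of smaller degree. Write
\[
Dy_j=f_j(\xi,x)+(\text{order}\ge2\text{ in }y),\qquad
Dx_i=\sum_l g_{il}(\xi,x)\,y_l+(\text{order}\ge3\text{ in }y),
\]
and define
\[
Z=\{f_1=\dots=f_\ell=0\}\subset\mathfrak t\times\C^k,\qquad J=(\partial f_j/\partial x_i).
\]
Halperin's finiteness criterion (\cite{Ha}, \cite[\S32]{FHT}) says that $\C[x]/(f_j(0,x))$ is finite-dimensional. By the graded Nakayama lemma, the projection $Z\to\mathfrak t$ is a finite morphism. Denote its fibres by $Z_\xi$.

For $\xi\in\mathfrak t$, let $K(\xi)$ be the smallest subtorus whose complexified Lie algebra contains $\xi$. Let $A_\xi$ be the $\Z/2$-graded differential algebra obtained by evaluating $(R\otimes\Lambda V,D)$ at $\xi$.

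\smallskip
\emph{Step 1: $H(A_\xi)\cong H^*(M^{K(\xi)})$ as $\Z/2$-graded algebras, and $Z_\xi\neq\emptyset$.}

Put $K=K(\xi)$, and let $\mathcal O$ be the local ring of $R_K$ at $\xi$. No nonzero character of $K$ vanishes at $\xi$. By localization, the homology of $\mathcal O\otimes\Lambda V$ is the free module $\mathcal O\otimes H^*(M^K)$. Divide successively by a regular system of parameters of $\mathcal O$. Each parameter acts injectively on the complex and on its homology, so taking these quotients commutes with taking homology. This gives the isomorphism.

If $Z_\xi$ were empty, then $1=\sum b_j(x)f_j(\xi,x)$ for some polynomials $b_j$. The exact element $D(\sum b_jy_j)$ of $A_\xi$ would be $1$ plus a nilpotent, hence a unit. That forces $H(A_\xi)=0$, contrary to $M^T\ne\emptyset$.

\smallskip
\emph{Step 2: if $K(\xi)$ has codimension at most two and $a\in Z_\xi$, then $J(\xi,a)$ has rank $k$, and $\ell\le k+1$.}

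Put $A=A_\xi$. The assignment $x\mapsto a$, $y\mapsto0$ is a map of differential algebras $\epsilon:A\to\C$. Let $I$ be its kernel. By Step 1, $H(A)$ is a product of exterior algebras on one odd generator. Let $e$ be an even cocycle representing the primitive idempotent on which $\epsilon=1$. Then $\epsilon$ extends to $A'=A[e^{-1}]$, with kernel $I'$, and $H(A')=\Lambda(z)$ with $z$ odd.

Let $U$ be a copy of the $\Z/2$-graded vector space $I'$, and let
\[
B=\Lambda(z)\otimes\Lambda(U\oplus DU),\qquad Dz=0.
\]
Send $z$ to a representing cocycle and $U$ identically to $I'$. This defines a surjective quasi-isomorphism $\varphi:B\to A'$ of augmented algebras.

The map $A\to A'$ lifts to a map $\psi:A\to B$, one generator at a time. Indeed, suppose $\psi$ is defined on the generators preceding $v$, and choose $b$ of the same parity with $\varphi(b)=v$. Then $Db-\psi(Dv)$ is a cocycle in the acyclic complex $\ker\varphi$. We can therefore correct $b$ by an element of $\ker\varphi$ so that $Db=\psi(Dv)$.

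Now pass to augmentation ideals modulo their squares. The composite $A\to B\to A'$ induces an isomorphism $I/I^2\cong I'/I'^2$, and the corresponding complex for $B$ has homology $\C z$. Hence
\begin{equation}\label{lin}
H^{\rm even}(I/I^2)=0,\qquad \dim H^{\rm odd}(I/I^2)\le1 .
\end{equation}
The complex $I/I^2$ has basis $x_i-a_i$, $y_j$. Its differential is $J(\xi,a)$ on the odd part and $(g_{il}(\xi,a))$ on the even part.

We claim that the second matrix is zero. The terms linear in $y$ in the equation $D^2y_j=0$ show that each vector field $X_l=\sum_i g_{il}(\xi,x)\,\partial/\partial x_i$ preserves the ideal $(f_j(\xi,x))$. Its local flow therefore preserves $Z_\xi$. Since $Z_\xi$ is finite, $X_l(a)=0$, which proves the claim. Now \eqref{lin} says that $J(\xi,a):\C^\ell\to\C^k$ is onto and has kernel of dimension at most one.

\smallskip
\emph{Step 3: $k=0$.}

Steps 1 and 2, applied to a generic $\xi$, give $k\le \ell\le k+1$. The finite map $Z\to\mathfrak t$ is onto, so $Z$ has an irreducible component $Z_0$ of dimension $d$. The $f_j$ are homogeneous for positive weights, so $Z_0$ contains the origin.

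Suppose $k\ge1$, and let $W\subset Z_0$ be the locus where $J$ has rank less than $k$. By minimality $J(0,0)=0$, so $W\neq\emptyset$. A nonempty zero locus of the maximal minors of a $k\times\ell$ matrix has codimension at most $\ell-k+1$ \cite{EN}. Thus $\dim W\ge d-2$, and the image of $W$ in $\mathfrak t$ is a nonempty closed subvariety of dimension at least $d-2$.

Such a variety is not covered by countably many linear subspaces of codimension at least three. So there is $(\xi,a)\in W$ for which $K(\xi)$ has codimension at most two. This contradicts Step 2.

Hence $k=0$ and $\ell\le1$. For generic $\xi$ we have $H^{\rm odd}(A_\xi)\ne0$ by Step 1, so $\ell=1$.
\end{proof}

\section{Even dimensions}

In this section $M$ is as in Theorem \ref{even} and $T=T^5$. All strata considered are toral, so they have no odd cohomology. Call a stratum of rank at most two \emph{exceptional} if it is rationally $S^2\times\HP^m$ with $m\ge1$. By (P3) and (P4), it suffices to show that there is no exceptional stratum.

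By (P3), exceptional strata have rank exactly two. Moreover:
\begin{itemize}
\item[$(*)$] A stratum of rank at most two with a nonzero class in $H^2$ of square zero is a $2$-sphere or is exceptional.
\end{itemize}

The first lemma is a well-known property of actions on cohomology projective spaces.

\begin{lemma}\label{join}
Let $Q$ be a standard stratum of positive rank, and let $q,q'\in Q^T$. Then $q$ and $q'$ lie in one component of $Q^{K''}$ for some subtorus $K''\supset K_Q$ of codimension one in $T$.
\end{lemma}

\begin{proof}
We may assume that $q'$ is not in the component $C$ of $Q^T$ through $q$. Let $z$ generate $H_T^*(Q)$ over $R_T$. The equivariant Poincar\'e dual of $C$ is a polynomial $g(z)$ with coefficients in $R_T$. Its value is $0$ at $q'$, and is the product of the normal weights of $C$ at $q$. So $z(q)-z(q')$ divides this product, and is therefore divisible by some weight $\delta$. Apply (P6) to $K''=(\ker\delta)^0$.
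\end{proof}

\begin{lemma}\label{sq}
Let $P\subset X$ be strata with $P$ exceptional, and suppose $H^i(X)\to H^i(P)$ is an isomorphism for $i\le4$. Then a generator $\bar u\in H^2(X)$ has a lift $u\in H^2_T(X)$ such that $u^2=0$ in $H^*_K(X)$ for some subtorus $K\supset K_P$ of codimension one.
\end{lemma}

\begin{proof}
Choose $p\in P^T$ and a lift with $u(p)=0$. Since $\bar u^2=0$, we have $u^2=\alpha u+b$ with $\alpha,b\in R_T$. Evaluating at $p$ gives $b=0$. In $H^*_{K_P}(P)=R_{K_P}\otimes H^*(P)$ the relation reads $0=\alpha\otimes\bar u$, so $\alpha$ vanishes on $\Lie K_P$. Choose $K\supset K_P$ of codimension one with $\alpha|_{\Lie K}=0$.
\end{proof}

If $u^2=0$ in $H^*_K(X)$, then $u$ has value zero at every $K$-fixed point. Its restriction to a component $E$ of $X^K$ is then $1\otimes\bar u|_E$.

\begin{lemma}\label{spheres}
Let $P$ be exceptional, and let $K\supset K_P$ have codimension one. Suppose a generator $\bar u\in H^2(P)$ has a lift $u\in H^2_K(P)$ with $u^2=0$. Then every component $E$ of $P^K$ is a $2$-sphere with $\bar u|_E\ne0$.
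\end{lemma}

\begin{proof}
The module $H^*_K(P)$ has a basis $x^i,ux^i$ $(0\le i\le m)$, where $x$ has degree four. So multiplication by $u$ has kernel equal to its image. By localization, the same holds for multiplication by $\bar u|_E$ on $\operatorname{Frac}(R_K)\otimes H^*(E)$. Hence $\bar u|_E\ne0$. Since $\rk E\le1$, the claim follows from $(*)$.
\end{proof}

\begin{lemma}\label{three}
If $P$ is exceptional and $p\in P^T$, then $p$ is an isolated point of $M^T$, and $T_pP$ has at least three pairwise nonproportional weights.
\end{lemma}

\begin{proof}
Apply Lemmas \ref{sq} and \ref{spheres} with $X=P$, and let $E$ be the resulting $2$-sphere through $p$. If $T$ fixed $E$, any nonzero weight of $T_pP$ would give a rank one stratum $L$ with $E\subsetneq L\subset P$. This contradicts $(*)$. So $T$ rotates $E$. Since $E$ is a component of $M^K$, the point $p$ is isolated.

The weights of $T_pP$ span a plane. Suppose they lie on only two lines. One line belongs to $E$, and the other defines a rank one stratum $L$ of codimension two in $P$. As $\dim P\ge6$, the inclusion $L\subset P$ is $3$-connected by (P2). So $\bar u|_L\ne0$ and $\dim L\ge4$, which contradicts $(*)$.
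\end{proof}

\begin{proof}[Proof of Theorem \ref{even}]
Suppose $F$ is exceptional, and take $Y$ and $\pi$ from Lemma \ref{Y}. Then $\rk Y=3$. Since $\dim F\ge6$, we have $H^i(Y)\cong H^i(F)$ for $i\le4$. Take $\bar u$, $u$ and $K\supset K_F$ from Lemma \ref{sq}, applied to $F\subset Y$. Let $x\in H^4_K(Y)$ lift a generator of $H^4(Y)$. Its values are quadratic forms on $\Lie K$.

Call a component of $Y^K$ \emph{marked} if $\bar u$ restricts nontrivially to it. Fix $p\in F^T$, and let $E$ be the component of $Y^K$ through $p$. By Lemma \ref{spheres}, $E\subset F$ is a marked $2$-sphere.

\smallskip
\emph{Step 1: $x(E')\ne x(E)$ for every component $E'\ne E$ of $Y^K$.}

If $E'\subset F$, this follows from (P6), because $u$ and $x$ generate $H_K^*(F)$ and all values of $u$ on $Y^K$ are zero. Otherwise $E'$ is disjoint from $F$, so $\pi(E')\ne\pi(E)$ by Lemma \ref{Y}(b). In $H^4_K(Y)$ we can write $\pi=cx+\lambda u+b$ with $c\in\Q$ and $\lambda,b\in R_K$. Hence $x(E')\ne x(E)$.

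\smallskip
\emph{Step 2. Let $K'$ be a subtorus of codimension one in $K$ that contains $K_Y$, and let $\delta$ be a rational linear form on $\Lie K$ with kernel $\Lie K'$. Suppose components $E_1,E_2$ of $Y^K$ lie in one component $P$ of $Y^{K'}$, and $E_1$ is marked. Then $E_2$ is marked, and $x(E_2)-x(E_1)\in\Q\,\delta^2$.}

We may assume $E_1\ne E_2$. Then $P$ is a stratum of rank at most two and dimension greater than two, so it is exceptional by $(*)$, and $K_P=K'$. By Lemma \ref{spheres}, $E_2$ is marked.

Write $K=K'\times C$ with $C$ a circle. Then $H^*_K(P)=R_{K'}\otimes H^*_C(P)$. So $x|_P$ is the sum of a class in $H^4_C(P)$ and an $R_K$-linear combination of classes of degree at most two. The values of the first summand lie in $\Q\,\delta^2$. The second summand has constant value, because $H^2_K(P)=\Q u\oplus R_K^2$.

\smallskip
\emph{Step 3: the contradiction.}

By Lemma \ref{three}, $p$ is isolated. The weights of $T_pY$ span a space of dimension three. Choose $\beta,\beta'$ among them by (P5). Let $L$, $L'$ and $Q$ be the fixed components through $p$ of $(\ker\beta)^0$, $(\ker\beta')^0$ and $(\ker\beta\cap\ker\beta')^0$. All three lie in $Y$.

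The weights of $T_pQ$ lie on two lines, so $Q$ is not exceptional by Lemma \ref{three}. Hence $Q$ is standard. Since $\dim Q\ge4$, $(*)$ gives $\bar u|_Q=0$, so $E\not\subset Q$. Thus the weight of $E$ is not in the span of $\beta,\beta'$. Equivalently, $\beta$ and $\beta'$ remain independent on $\Lie K$.

Since $L$ and $L'$ have Euler characteristic at least two, we can choose $T$-fixed points $q\in L$ and $q'\in L'$ different from $p$. Neither lies on $E$. Indeed, if $q\in E$, then the linear form $u(q)-u(p)$ on $\Lie T$ would vanish on the two distinct hyperplanes $\Lie K$ and $\Lie K_L$. It would be zero, contrary to (P6) for the $T$-action on $E$. The same argument applies to $q'$.

Let $E'\ni q$ and $E''\ni q'$ be the components of $Y^K$. Apply Step 2 to $(K\cap K_L)^0$ and to $(K\cap K_{L'})^0$, and use Step 1. We find that $E'$ and $E''$ are marked, and that on $\Lie K$
\[
x(E')-x(E)=c\,\beta^2,\qquad x(E'')-x(E)=c'\beta'^2,\qquad c,c'\ne0 .
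\]
So the quadratic form $x(E'')-x(E')$ has rank two.

On the other hand, take $K''$ from Lemma \ref{join} for $q,q'\in Q$. Choose a subtorus $K'$ of codimension one in $K$ with $K_Y\subset K'\subset K''$. Then $E'$ and $E''$ lie in one component of $Y^{K'}$. By Step 2, $x(E'')-x(E')$ has rank at most one. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ell}]
If $n$ is odd, (P1) and (P3) show that the $T^5$-action satisfies the hypotheses of Proposition \ref{odd}. If $n$ is even, then $\chi(M)=\chi(M^T)>0$ by (P3). An elliptic space with positive Euler characteristic has no odd cohomology \cite{Ha}, so Theorem \ref{even} applies.
\end{proof}

\section{Symmetric spaces}

Rational cohomology cannot distinguish an odd quadric from $\CP^m$. We exclude it by a $2$-adic analysis of the weights. Weights modulo two are used for a different purpose in \cite{KWW1}.

\begin{proposition}\label{quadric}
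Suppose $M^{2m}$ satisfies {\rm (H)} and is a rational $\CP^m$. Then no $h\in H^2(M;\Z)$ satisfies $\int_Mh^m=\pm2$.
\end{proposition}

\begin{proof}
Suppose $h$ does. Since $H^1(M;\Z)=0$ and $H^3(BT;\Z)=0$, it lifts to $H^2_T(M;\Z)$. Let $F_0,F_1,\dots$ be the components of $M^T$, with $\dim F_i=2n_i$. The values $a_i=h(F_i)$ lie in the character lattice $\Lambda$ of $T$, and are distinct by (P6). Let $v$ denote the $2$-adic valuation. For a stratum $S$, put $\deg S=|\int_Sh^{\dim S/2}|$.

\smallskip
\emph{Step 1: every stratum $S$ of rank at most two, toral or not, has cohomology generated by $h$, and}
\begin{equation}\label{count}
\tfrac12\dim S+1=\sum_{F_i\subset S}(n_i+1).
\end{equation}

The set $S^T$ is a union of components of $M^T$. By localization, $\operatorname{Frac}(R_T)\otimes_{R_T} H_T^*(S)$ is therefore generated by $h$. By (P3) its dimension is $\chi(S)$.

If $h$ vanishes in $H^2(S)$, then $h|_S\in R_T$, so $\chi(S)=1$ and $S$ is a point. Assume it does not vanish. If $S$ were rationally $S^2\times\HP^j$ with $j\ge1$, then $h$ would satisfy a quadratic equation over $R_T$. This would give $\chi(S)\le2$, which is false. By (P3), $S$ is a rational complex projective space with generator $h$. Formula \eqref{count} is the equality $\chi(S)=\chi(S^T)$.

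\smallskip
\emph{Step 2: the weights at $F_0$.}

For a subgroup $A\subset\Lambda$, let $H_A\subset T$ be the common kernel of its elements. Write $i\sim_Aj$ if $F_i$ and $F_j$ lie in one component of $M^{H_A}$. This equivalence relation persists when $A$ is enlarged. It implies $a_i-a_j\in A$, as one sees by restricting $h$ to $H^2(BH_A;\Z)=\Lambda/A$ at the two fixed components.

For $i\ne j$, let $e_{ij}$ be a primitive vector proportional to $a_i-a_j$. By (P6), $i\sim_{\Z e_{ij}}j$. Put $w_{ij}=2^te_{ij}$, where $t$ is maximal subject to $i\sim_{\Z w_{ij}}j$. Then
\[
a_i-a_j=\mu_{ij}w_{ij}\quad\text{with }\mu_{ij}\in\Z\setminus\{0\}.
\]
Put $s_{ij}=v(\mu_{ij})\ge0$.

For primitive $e$ and $t\ge0$, apply \eqref{count} to the stratum through $F_0$ belonging to $A=2^t\Z e$. It shows that the number of normal weights of $F_0$ in $A$ equals $\sum_{w_{0j}\in A}(n_j+1)$. Hence the normal weights of $F_0$ are odd multiples of the $w_{0j}$, with $w_{0j}$ used $n_j+1$ times. In particular the $a_j-a_0$ span $\Lambda\otimes\Q$.

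\smallskip
\emph{Step 3: all $s_{0j}$ are equal.}

Suppose $a_i,a_j,a_k$ are not collinear, and put $A=\Z w_{ij}+\Z w_{jk}$. Then $F_i,F_j,F_k$ lie in one component $S$ of $M^{H_A}$. By Step 1 and (P6), $F_i$ and $F_k$ lie in one component of $S^{\ker e_{ik}}$. Thus $i\sim_Bk$ for $B=A\cap\Z e_{ik}$. By the maximality in the definition of $w_{ik}$, an odd multiple of $w_{ik}$ lies in $B\subset A$. The equation
\[
\mu_{ik}w_{ik}=\mu_{ij}w_{ij}+\mu_{jk}w_{jk}
\]
now gives $s_{ik}\le s_{ij}$ and $s_{ik}\le s_{jk}$. By symmetry the three numbers agree. If $a_0,a_j,a_k$ are collinear, compare both $s_{0j}$ and $s_{0k}$ with $s_{0l}$ for some $a_l$ off their line. So all $s_{0j}$ have a common value $s$.

\smallskip
\emph{Step 4: degrees.}

Let $X\supset F_0$ be $M$ or a toral stratum of rank one. By (P6), $F_j\subset X$ exactly when $a_j-a_0$ vanishes on $\Lie K_X$. The class
\[
(h-a_0)^{n_0}\prod_{j\ne0,\ F_j\subset X}(h-a_j)^{n_j+1}
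\]
has degree $\dim X$, and it vanishes on all components of $X^T$ except $F_0$. Let $\varepsilon$ be the product of the normal weights of $F_0$ in $X$. The Atiyah--Bott--Berline--Vergne integration formula gives
\[
\deg X=\pm\deg F_0\cdot\varepsilon^{-1}\prod_{j\ne0,\ F_j\subset X}(a_0-a_j)^{n_j+1}.
\]
By Steps 2 and 3,
\[
v(\deg X)=v(\deg F_0)+s\,(\tfrac12\dim X-n_0).
\]
For $X=M$ the left side is $1$, and $m-n_0\ge5$. Hence $s=0$, and $v(\deg X)=v(\deg F_0)=1$ for every such $X$. In particular $n_0>0$.

Take $Y\supsetneq F_0$ from Lemma \ref{Y}. For $X\in\{F_0,Y\}$ of dimension $2m_X$ and for $0\le j\le m_X$, let $\delta_X(j)$ be the valuation of the divisibility of $h^j$ in $H^{2j}(X;\Z)/\text{torsion}\cong\Z$. This is nondecreasing in $j$. Poincar\'e duality gives
\[
\delta_X(j)+\delta_X(m_X-j)=v(\deg X)=1.
\]
So $m_X$ is odd, and $\delta_X(j)=1$ exactly when $j>m_X/2$.

Put $j=(n_0+1)/2\le n_0$. The map $H_{2j}(F_0;\Z)\to H_{2j}(Y;\Z)$ is onto by Lemma \ref{Y}(a). Hence $\delta_Y(j)=\delta_{F_0}(j)=1$, and so $m_Y<n_0+1$. This contradicts $Y\supsetneq F_0$.
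\end{proof}

\begin{proof}[Proof of Theorem \ref{sym}]
The ring $H^*(N)$ is the tensor product of an exterior algebra and the quotient of a polynomial algebra by a regular sequence \cite[Ch.~XI]{GHV}. On $M$, choose cocycles representing the generators and primitives for the relations. This gives a quasi-isomorphism from a finitely generated Koszul model to the Sullivan--de Rham algebra of $M$. So $M$ is elliptic, and $M$ and $N$ are standard by Theorem \ref{ell}.

Homogeneous spaces with singly generated rational cohomology are classified; see \cite[pp.~195--196]{Be} and \cite[Table B]{KZ}. The simply connected compact symmetric spaces among them are the rank one spaces, the odd quadrics, $SU(3)/SO(3)$ and $G_2/SO(4)$. The last two have dimensions $5$ and $8$, whereas (H) forces $n\ge10$. The Cayley plane is not standard. This proves (a).

The hyperplane class of the quadric of complex dimension $m$ satisfies $\int h^m=2$. So (b) follows from (a) and Proposition \ref{quadric}.
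\end{proof}

\section{Cohomology in low degrees}

The use of binary codes here goes back to Wilking \cite{Wi}. We replace the Griesmer bound of \cite{Ke} by the linear programming bound \cite{MRRW}, in the eigenvalue form of \cite{FT,NS}, applied to only about $t$ of the coordinates. Write $|w|$ for the Hamming weight.

\begin{lemma}\label{code}
There is an absolute constant $C_1\geq 0$ with the following property. Let $\ell\geq 1$ and $1\le t\le\ell+3$ be integers. Let $C\subset\Z_2^\ell$ be a subgroup with $\ell-2|w|<t/2$ for all nonzero $w\in C$. Then
\[
|C|\le\ell\cdot2^{\min\{(t+1)/2,\ 0.36t+C_1\}}.
\]
\end{lemma}

\begin{proof}
Put $\sigma(w)=\ell-2|w|$ and $s=\lceil t/2\rceil-1$, so that $\sigma\le s$ on $C\setminus\{0\}$. Suppose $B\subset\Z_2^\ell$ induces a subgraph of the cube whose largest adjacency eigenvalue is at least $s+1$. We claim that $|C|\le\ell|B|$.

Let $g\ge0$ be a unit eigenvector for this eigenvalue, extended by zero, and put $G(w)=\sum_ag(a)(-1)^{a\cdot w}$. Multiplication by $\sigma$ acts on Fourier coefficients as the adjacency operator. So $(\sigma-s-1)G$ has nonnegative Fourier coefficients, and hence so does $(\sigma-s-1)G^2$. The sum over $C$ of a function with nonnegative coefficients is at least $|C|$ times its constant coefficient. The constant coefficient of $G^2$ is $1$. Therefore
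\[
|C|\le\sum_{C}G^2\le\sum_C(\sigma-s)G^2\le\ell\,G(0)^2\le\ell|B|,
\]
which proves the claim.

If $\ell\le s$, then $|C|\le2^s$. Otherwise take for $B$ a subcube of dimension $s+1$. This proves the first bound.

For the second bound, let $q=t-3\le\ell$ and $\theta=0.068$. Let $B$ be the Hamming ball of radius $\lfloor\theta q\rfloor$ in $\Z_2^q\subset\Z_2^\ell$. The binary entropy of $\theta$ is less than $0.359$, so $|B|\le2^{0.36t}$. The adjacency pairing between the $\ell^2$-normalized indicator functions of the spheres of radii $i$ and $i+1$ is $\sqrt{(i+1)(q-i)}$. Hence the sum of the outermost $\lfloor\sqrt q\rfloor$ of these functions has Rayleigh quotient
\[
\bigl(2\sqrt{\theta(1-\theta)}+o(1)\bigr)q .
\]
Since $2\sqrt{\theta(1-\theta)}>0.503$, this exceeds $s+1$ once $t$ exceeds an absolute constant. The remaining values of $t$ are covered by the first bound if $C_1$ is large.
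\end{proof}

\begin{proof}[Proof of Theorem \ref{log}]
A standard manifold of dimension greater than $t$ is $t$-standard. Conversely, a closed orientable $t$-standard manifold of dimension $m\geq 4$ with $t\ge m/2+2$ is standard. For the model of a point this is immediate from Poincar\'e duality. Otherwise let $x$ be the generator, of degree $e\in\{2,4\}$, and choose a multiple $i$ of $4$ with $|i-m/2|\le2$. Duality between degrees $i$ and $m-i$, both at most $t$, gives $e\mid m$ and $x^{m/e}\ne0$. Duality also determines the remaining Betti numbers.

Put $C_0=C_1+4$. By (P1), a torus $T$ of dimension at least $r-1$ acts with a fixed point $p$. We show by induction on $m=\dim X$ that every stratum $X$ through $p$ is standard or $c$-standard. The case $X=M$ proves the theorem.

If $\dim K_X\ge4$, then $X$ is standard by (P3). Otherwise the quotient of $T$ acting effectively on $X$ has dimension at least $r-4$; in particular $m\ge4$. Put $\ell=\lfloor m/2\rfloor$ and $t=\min\{c,\ell+3\}$. The isotropy representation at $p$ embeds the $2$-torsion of this quotient as a subgroup $C\subset\Z_2^\ell$. An element $w\in C$ has a fixed component of codimension $2|w|$ through $p$. We have
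\[
|C|\ge2^{r-4}\ge2\ell\cdot2^{\min\{t/2,\ 0.36t+C_1\}}.
\]
By Lemma \ref{code}, some nonzero $w\in C$ satisfies $\ell-2|w|\ge t/2$.

The fixed component $X'$ of $w$ through $p$ is a stratum of codimension $k=2|w|>0$ in $X$, with $m-2k\ge t$. So $\dim X'>t$, and $X'$ is $t$-standard by induction. By (P2) the inclusion $X'\subset X$ is $(t+1)$-connected, so $X$ is $t$-standard. If $t=c$ we are done. Otherwise $t=\ell+3\ge m/2+2$, and $X$ is standard.
\end{proof}

\end{document}
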